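\documentclass[a4paper,10pt]{article}
\usepackage[scale=0.768]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bc}{\mathbf c}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title{A trapped wave in a periodic waveguide: failure of absolute continuity in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Methods that deform the contour of the inverse Floquet-Bloch transform require the singular Floquet parameters to be isolated. For closed periodic waveguides this is equivalent to the absence of square integrable solutions, which has long been expected whenever the coefficients are smooth. We show that it is false in three dimensions. We construct a sound-soft waveguide, bounded by three planes and a smooth periodic surface, and a smooth positive periodic refractive index, for which the Helmholtz equation has a nontrivial solution with double exponential decay. The spectrum is therefore not absolutely continuous, the quasi-periodic problem is singular for every complex Floquet parameter, and the limiting absorption principle fails. The solution is a chain of evanescent modes whose frequencies grow geometrically. The modes are coupled by thin periodic potentials, which are found by a contraction argument.

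\medskip\noindent
{\bf Keywords: periodic waveguides, periodic surfaces, Floquet-Bloch transform, absolute continuity, flat bands, limiting absorption principle}
\end{abstract}

\section{Introduction}

The Floquet-Bloch transform turns a scattering problem with a periodic surface into a family of problems on one cell. Zhang \cite{Z22} extended this family analytically in the Floquet parameter, moved the contour of the inverse transform away from the singular parameters, and deduced exponential convergence of perfectly matched layers. The last section of \cite{Z22} proposes to treat structures with guided modes in the same way, and \cite{KZ} does so for planar open waveguides. The radiation conditions for closed waveguides in \cite{Ho,FJ,KL} rest on the same transform.

All these arguments need the singular parameters to be isolated. For a closed waveguide, the only alternative is that every complex parameter is singular. This happens exactly when there is a square integrable solution, that is, a flat band in the dispersion relation \cite{Ku93}. Whether it can happen is the absolute continuity problem for periodic waveguides, and it is the subject of this paper.

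Let $\zeta$ be a smooth positive periodic function and let
\[
 \Omega:=\{x\in\R^3:\ 0<x_2<\zeta(x_1),\ 0<x_3<\pi\}.
\]
For a refractive index $n$ that is smooth, positive and periodic in $x_1$, we consider
\begin{equation}\label{eq:helm}
 \Delta u+k^2nu=0\ \text{ in }\Omega;\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
The common expectation is that smooth periodic problems of second order have no nontrivial solutions in $L^2$; see the survey \cite{Ku16}. Thomas \cite{Th} proved this for Schr\"odinger operators in the whole space. For waveguides it is known in the plane \cite{SW,SS}, for Schr\"odinger operators in straight cylinders \cite{KF}, and when the domain and the coefficients are symmetric about a plane orthogonal to the axis \cite{Fr}. The known counterexamples use either coefficients that are not Lipschitz, so that unique continuation fails \cite{Fi}, or the topology of a covering manifold \cite{KOS}. To our knowledge the question has remained open for general three-dimensional waveguides.

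We answer it in the negative: {\em there are $\zeta$ and $n$ for which \eqref{eq:helm} has a nontrivial solution in $H^1_0(\Omega)$} (Theorem \ref{th:main}). Hence none of the three restrictions above (two dimensions, straight walls, mirror symmetry) can simply be dropped.

The waveguide consists of narrow channels and large chambers of length $R$. A wave that oscillates with frequency $r$ in $x_3$ decays across a chamber like $e^{-crR}$. A wave that oscillates mainly in $x_2$ can cross it with a decay of only $e^{-Cr\log R}$. So a wave of the first kind can be overtaken by a wave of the second kind with a much higher frequency. In the next channel the roles are exchanged again, and only a fixed factor in frequency is lost. Such relays between transversal directions go back to Pli\'s \cite{Pl} and Meshkov \cite{Me}. Krymskii, Logunov and Pagano \cite{KLP} used them to obtain double exponential decay in a cylinder with non-periodic coefficients.

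The difficulty here is periodicity: a potential introduced for one relay acts on all the others. We give each potential a thickness comparable to its transversal wavelength, so that it scatters all other waves boundedly. The unwanted modes can then be removed simultaneously, apart from one degenerate mode wherever the two halves of the chain cross in frequency. These last modes vanish because the operator is self-adjoint.

Section 2 defines the waveguide and the chain of waves. Section 3 extends each wave to its neighbours, and Section 4 constructs the potentials. The main theorem is proved in Section 5. Its consequences for the Floquet-Bloch transform are drawn in Section 6, and Section 7 contains some comments.

\section{The waveguide}

We take $k=1/2$; any other wavenumber is obtained by scaling. The parameters are chosen in the following order:
\begin{itemize}
\item $K=100$, a large absolute constant $d\geq40$, and $\ell=16Kd$;
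\item a large integer $\kappa$, with $R:=\kappa^2$ and $\Lambda:=\kappa^{3/2}$;
\item a small $\eta>0$ with $1/\eta\in\N$, and then a large $M\in4\N$;
\item a large integer $\rho$ with $\eta\rho\in\N$.
\end{itemize}
The constants $C,c>0$ may depend on all parameters except $\rho$. They never depend on the indices $m,j,\nu$ below. Until Section 6 all functions are real. Solutions are locally in $H^1$ up to the walls and vanish there.

Define $b_m$, $m\in\Z$, by $b_0=0$, $b_{2i+1}-b_{2i}=\ell$ and $b_{2i+2}-b_{2i+1}=R+2d$. Fix a smooth function $\zeta_0$ that equals $\pi$ outside $(0,R)$ and satisfies
\[
 |\zeta_0'|\leq1,\qquad \zeta_0(x_1)\geq\max\{\pi,\tfrac12\min(x_1,R-x_1)\}.
\]
On each {\em chamber} $(b_{2i+1}+d,\,b_{2i+2}-d)$ let $\zeta$ be the translate of $\zeta_0$, and let $\zeta=\pi$ elsewhere. The intervals $(b_{2i},b_{2i+1})$ are the {\em channels}. The period of $n$ will be $L:=b_M$. The $m$-th {\em gate} and its neighbourhood are
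\[
 \Sigma_m:=\Omega\cap\{|x_1-b_m|<1/\rho\},\qquad N_m:=\Omega\cap\{|x_1-b_m|<4\}.
\]
Near $\Sigma_m$ we use the coordinate $s=x_1-b_m$ if $m\geq1$, and $s=b_m-x_1$ if $m\leq0$.

For $j=(j_2,j_3)\in\N^2$ and $\xi=(\xi_2,\xi_3)\in\N_0^2$ put
\[
 e_j:=\sin j_2x_2\,\sin j_3x_3,\qquad E_\xi:=\cos\xi_2x_2\,\cos\xi_3x_3,\qquad \beta_j=\beta(j):=\sqrt{|j|^2-1/4}.
\]
Then $\beta_j\geq0.9|j|$. If $e_j$ is extended as an odd function of each index, then
\begin{equation}\label{eq:prod}
 E_\xi\, e_j=\tfrac14\sum_{\pm,\pm}e_{(j_2\pm\xi_2,\,j_3\pm\xi_3)}.
\end{equation}

We attach one wave to each gate. It is of type B if $s$ increases towards a chamber, and of type A otherwise. Its frequency $r_m$ is given, for $i\geq0$, by
\[
\text{type A: }\ r_{2i+2}=K\kappa^{i+1}\rho,\quad r_{-2i-1}=K^2\kappa^{i+1}\rho;\qquad
\text{type B: }\ r_{2i+1}=\kappa^i\rho,\quad r_{-2i}=K\kappa^i\rho .
\]
For $m\neq0$ let $m^-$ be the neighbour of $m$ closer to $0$. We call $m$ a successor of $m^-$. Thus $r_m=K\kappa\,r_{m^-}$ for type A and $r_m=r_{m^-}/K$ for type B. With $r=r_m$, the table defines the mode $\bj_m$ of the wave, a set $D_m$ of modes to be removed, and a set $S_m$ of frequencies of potentials.
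\[
\begin{array}{c|c|c|c}
 &\bj_m&D_m&S_m\\ \hline
\text{type A}&(r,\eta r)& j_2<r/2,\ \ j_3<r/4&|\xi_2-r|<r/2,\ \ \xi_3<r/2\\
\text{type B},\ m\neq0&(\eta r,r)& j_2\leq\Lambda r,\ \ j_3<r/2&\xi_2\leq(\Lambda+\eta)r,\ \ |\xi_3-r|<r/2\\
m=0&(\eta r,r)&|j|\leq2\Lambda r&|\xi|\leq C_1r
\end{array}
\]
Here $C_1:=10\Lambda/\eta$. In all cases $|\xi|\leq C_1r_m$ on $S_m$, and $r_m\leq\beta_{\bj_m}\leq1.01r_m$. By \eqref{eq:prod}, the product $E_\xi e_{\bj_m}$ contains a mode from $D_m$ only if $\xi\in S_m$. The wave itself is
\[
 U_m:=e^{-\beta_{\bj_m}s}\,e_{\bj_m}.
\]
Its amplitude is defined by $a_0=1$ and $a_m=e^{-\theta_m}a_{m^-}$, where $\theta_m:=\Lambda r_{m^-}/2$ for type A and $\theta_m:=6\ell r_m$ for type B. For large $\kappa$ we have $\theta_m\geq r_m$. Moreover,
\begin{equation}\label{eq:sizes}
 \rho\kappa^{(|m|-1)/2}\leq r_m\leq K^2\rho\kappa^{(|m|+1)/2},\qquad r_m\leq\log(1/a_m)\leq C_2\rho\kappa^{|m|/2}\quad(m\neq0),
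\end{equation}
where $C_2$ depends only on $\kappa$.

Gates with $m\equiv m'\pmod M$ carry the same potential. The following lemma shows when their requirements can interfere.

\begin{lemma}\label{lm:cross}
Let $m\equiv m'\pmod M$ and $m\neq m'$. Then $S_m\cap S_{m'}=\emptyset$, unless $\{m,m'\}$ is one of the {\em crossing pairs}
\[
 m_\nu:=1+\nu M/2,\qquad m_\nu':=1-\nu M/2,\qquad \nu\geq1 .
\]
The wave $m_\nu$ is of type B, the wave $m'_\nu$ is of type A, and $r_{m'_\nu}=K^2r_{m_\nu}$.
\end{lemma}

\begin{proof}
If the two waves have the same type, or if one index is $0$, their frequencies differ by a factor of at least $\kappa^{M/2}$. The sets are then disjoint for large $M$. For different types an intersection requires $1<r_A/r_B<3\Lambda$. For odd indices this ratio is $r_{-2i'-1}/r_{2i+1}=K^2\kappa^{i'+1-i}$. For even indices it is $r_{2i+2}/r_{-2i'}=\kappa^{i+1-i'}$. In both cases $i+i'+1$ is a multiple of $M/2$, so the exponent of $\kappa$ is even. Since $\kappa^2>\max(3\Lambda,K^2)$, only the ratio $K^2$ remains. It occurs for $i=i'+1=\nu M/4$.
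\end{proof}

The wave $m=0$ has to decay in both directions, so we add a well. Let $\chi\in C_0^\infty(d,d+1)$ satisfy $0\leq\chi\leq1$ and equal $1$ on an interval of length $1/2$. The bottom of the spectrum of $-\partial_1^2-\gamma\chi$ on $\R$ depends continuously on $\gamma$. It is $0$ for $\gamma=0$, and it is at most $4\pi^2-\gamma$. Hence it equals $-\beta_{\bj_0}^2$ for some $\gamma\in(0,2r_0^2]$. Normalize the ground state by $\phi_0(x_1)=\exp(\beta_{\bj_0}x_1)$ for $x_1\leq d$. The Riccati equation gives $\phi_0'/\phi_0\leq\beta_{\bj_0}$, so
\begin{equation}\label{eq:well}
 0<\phi_0(x_1)\leq\exp\big(\beta_{\bj_0}(2d+2-x_1)\big)\quad\text{for }x_1\geq d+1 .
\end{equation}
Let $q\leq0$ be the $L$-periodic extension of $-\gamma\chi$, and put
\[
 P:=-\Delta-\tfrac14+q(x_1).
\]
We look for a small $L$-periodic potential $V$, supported in the gates, and a solution of $(P+V)u=0$. This is \eqref{eq:helm} with $n=1-4q-4V$.

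It remains to fix the norms. Let $\iota(m)$ be the integer nearest to $2|m|/M$, rounding up at ties, and let $\Phi_m:=2^{\iota(m)}$. In the gate $\Sigma_m$ we use the weights
\[
 w_j(s):=\exp\big(-s\min(|j|,3\Lambda r_m)\big),\qquad
 \omega_j:=\exp\big(\Phi_m\min(1,2|j-\bj_m|/r_m)\big).
\]
If $m\neq0$, then $\omega_j=e^{\Phi_m}$ on $D_m$. For $v=\sum v_j(s)e_j$ and $f=\sum f_j(s)e_j$ on $\Sigma_m$, write $[f_j]:=\int|f_j|/w_j\dd s$ and define Banach spaces by
\[
 \|v\|_{X_m}:=\sum_j\omega_j|j|\sup_s\frac{|v_j|}{w_j},\qquad
 \|f\|_{Y_m}:=\sum_j\omega_j[f_j],\qquad
 \|f\|_{Z_m}:=\|f\|_{Y_m}+\sum_{j\in D_m}\omega_j|j|[f_j].
\]
The solution of $Pv=f$ in a straight guide, and its two far field coefficients, are
\[
 (Gf)_j(s):=\frac1{2\beta_j}\int e^{-\beta_j|s-s'|}f_j(s')\dd s',\qquad
 A_j(f):=\int e^{\beta_js}f_j\dd s,\qquad B_j(f):=\int e^{-\beta_js}f_j\dd s .
\]
Since $w_j(s')/w_j(s)\leq e^{|j||s-s'|}$, we have
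\begin{equation}\label{eq:G}
 \|Gf\|_{X_m}\leq C\|f\|_{Y_m},\qquad |A_j(f)|\leq C[f_j]\quad(j\in D_m).
\end{equation}
For $m=0$ the second estimate also holds for $B_j$, because $|j|/\rho\leq C$ on $D_0$. Let $Y_m^0$ be the closed subspace of $Y_m$ on which $A_j=0$ for all $j\in D_m$. For $m=0$ we require in addition that $B_j=0$ for all $j\in D_0$.

\section{Extension of the waves}

We now continue each wave to the two neighbouring gates. It must be negligible at its successor, and it must not be too large at its predecessor.

\begin{lemma}\label{lm:ext}
Let $f\in Y^0_m$ and $v=\lambda U_m+Gf$, where $|\lambda|+\|f\|_{Y_m}\leq1$. Fix one side $\pm s>0$ and let $m'$ be the neighbour of $m$ on that side. There are functions $h^\pm$ and $v^\pm$, depending linearly on $(\lambda,f)$, with the following properties.
\begin{itemize}
\item[1)] $Ph^\pm=0$ in $N_m$ and $\|h^\pm\|_{L^2(N_m)}\leq Ce^{-\eta r_m}$.
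\item[2)] $Pv^\pm=0$ between $\Sigma_m$ and the far end of $N_{m'}$, and $v^\pm=v+h^\pm$ for $1/\rho<\pm s<4$.
\item[3)] If $m'$ is a successor of $m$, then $\|v^\pm\|_{L^2(N_{m'})}\leq Ce^{-2\theta_{m'}}$.
\item[4)] If $m\neq0$, the $L^2$ norm of $v^\pm$ over its whole domain is at most $Ce^{\theta_m/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $r=r_m$. Outside the gate, $Gf$ is a sum of {\em outgoing} modes $\alpha_je^{-\beta_j|s|}e_j$ with $\sum|\alpha_j|e^{-|j|}\leq1$. The sum of their moduli is at most $e^{3\Lambda r/\rho}\leq e^{r/2}$. On the side $s>0$ only modes $j\notin D_m$ occur, and there we also count $U_m$ as outgoing. If $m=0$, the restriction $j\notin D_0$ holds on both sides. The bound 4) for outgoing modes will be evident in each of the four cases.

\medskip\noindent
{\em Case 1. A channel without a well.} Take $h^\pm=0$ and $v^\pm=v$. On the side $s>0$ the wave is of type A and all modes have $|j|\geq r/4$. On $N_{m'}$ they are bounded by $Ce^{-r\ell/8}\leq Ce^{-2\theta_{m'}}$. On the side $s<0$ the wave is of type B, and $|v|\leq Ce^{3r\ell}=Ce^{\theta_m/2}$.

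\medskip\noindent
{\em Case 2. A channel with a well.} Let $y$ be the signed distance from $b_m$, increasing towards $b_{m'}$. The well lies in $y\geq d$. Consider first an outgoing mode with $|j|\geq\max(4r_0,r/4)$. Then $(0.9|j|)^2\leq\beta_j^2+q\leq\beta_j^2$. Let $p_j$ solve $p_j''=(\beta_j^2+q)p_j$ and be a multiple of $e^{-\beta_jy}$ beyond the well. By the Riccati equation, $-p_j'/p_j\in[0.9|j|,\beta_j]$. Hence we can normalize $p_j$ so that
\[
 p_j=e^{-\beta_jy}+c_je^{\beta_jy}\ \ (y\leq d),\qquad 0\leq c_j\leq e^{-2\beta_jd},\qquad p_j\leq2e^{-0.9|j|y}\ \ (y\geq0).
\]
We replace $e^{-\beta_jy}$ by $p_j$ and collect the terms $\alpha_jc_je^{\beta_jy}e_j$ in $h^\pm$. This gives 1). These modes are bounded by $Ce^{-r\ell/8}$ on $N_{m'}$.

All other modes are continued by solving their ordinary differential equation. There are three possibilities.

If $m\neq0,1$, then $r\geq16r_0$. The other modes occur only on the side $s<0$, and they satisfy $|\beta_j^2+q|\leq4r^2$. They stay below $Cre^{r+2r(\ell+4)}\leq Ce^{3r\ell}$.

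If $m=1$, the other modes have $|j|\leq4r_0=4Kr$. On reaching the well, they and their derivatives are at most $Cre^{2r\ell}$. The remaining distance is at most $d+5$, and it contributes a factor $e^{4Kr(d+5)}\leq e^{r\ell/2}$. This gives 4).

If $m=0$, the only other mode is $U_0$. It continues as $\phi_0e_{\bj_0}$, and 3) follows from \eqref{eq:well}.

\medskip\noindent
{\em Case 3. A chamber on the side $s>0$.} We work in the auxiliary guide that has this one chamber, two straight infinite ends and $q=0$. Let $\chi_1(s)$ be a smooth cutoff, equal to $1$ for $|s|\leq d/2$ and to $0$ for $|s|\geq d/2+1$. Let $g$ be the part of $P(\chi_1v)$ on the side under consideration. It is supported in $d/2\leq|s|\leq d/2+1$. If $Ph=-g$, then $h^\pm=h$ and $v^\pm=\chi_1v+h$ satisfy 2).

Here $P$ is coercive on $H_0^1$, and it preserves the frequency $j_3$. Suppose $g$ contains only frequencies $j_3\geq J\geq1$, and let $h=-P^{-1}g$. Let $\psi$ be $J/2$ times the distance in $x_1$ from the support of $g$. Testing with truncations of $e^{2\psi}h$ gives Agmon's estimate
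\begin{equation}\label{eq:agmon}
 \|e^{\psi}h\|_{L^2}\leq C\|g\|_{L^2},
\end{equation}
because $J^2-1/4-J^2/4\geq1/2$.

The wave is of type B, so every mode has $j_3\geq r/2$ or $j_2>\Lambda r$. The modes of the first kind give $\|g\|\leq Ce^{-r/2}$. By \eqref{eq:agmon} they contribute at most $Ce^{-rR/4}$ on $N_{m'}$. The remaining modes give $\|g\|\leq Ce^{-\Lambda r}$. Since $R/4\geq\Lambda$ and $\Lambda r=2\theta_{m'}$, we obtain 1) and 3).

\medskip\noindent
{\em Case 4. A chamber on the side $s<0$.} Define $g$ as in Case 3. The wave is of type A, so the modes with $j_3>\eta r$ are outgoing. They give $\|g\|\leq Ce^{-\eta r}$ and are treated by \eqref{eq:agmon}. The part with $j_3\leq\eta r$ satisfies $\|g\|\leq Ce^{r(d+3)}$. For each such $j_3$ we solve a planar problem.

Let $\Psi=t+\ii\sigma$ map the planar auxiliary guide conformally onto $\R\times(0,\pi)$, preserving the ends. It is smooth up to the boundary and $\Psi'\neq0$. In the straight ends, $\sigma-x_2$ is harmonic, bounded by $\pi$, and zero on the walls. Its gradient, and therefore that of $t-x_1$, decays exponentially with absolute constants. We fix $d$ so that $t-x_1$ oscillates by at most $1$ in each end, at distances $\geq d/2-1$ from the chamber.

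Consider the planar region from $N_{m'}$ to $N_m$ inclusive. The area of its image is $\int|\nabla\sigma|^2$. Compare $\sigma$ with $\pi x_2/\zeta(x_1)$, modified near the two end sections. By Dirichlet's principle, the area is at most an absolute multiple of $1+\int(1+\zeta'^2)\zeta^{-1}\dd x_1$. This is the argument of the Ahlfors distortion inequality. The image therefore lies well inside a rectangle $\mathcal R=I\times(0,\pi)$ with $|I|\leq C_0\log R$, where $C_0$ is absolute.

Orient $t$ so that it increases towards $N_m$. On $\mathcal R$ the planar operator becomes $-\Delta+Q$, with $Q=(j_3^2-\frac14)|\Psi'|^{-2}$. Let $\delta=1/|I|$ and $\tau=4r$. Choose $\varphi(t)$ with $\varphi''=-\delta$ and $1\leq\varphi'\leq2$ on $I$. Then
\[
 e^{-\tau\varphi}(-\Delta+Q)e^{\tau\varphi}=H_1+H_2,\qquad H_1=-\Delta+Q-\tau^2\varphi'^2,\quad H_2=-2\tau\varphi'\partial_t-\tau\varphi''.
\]
Let $p$ be smooth, zero on the long sides of $\mathcal R$ and zero near the short sides. Integration by parts produces no boundary terms, and
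\[
 \|(H_1+H_2)p\|^2\geq2(H_1p,H_2p)=4\tau\delta\|\partial_tp\|^2+\int\big(4\tau^3\delta\varphi'^2+2\tau\varphi'\partial_tQ\big)p^2\geq2\tau^3\delta\|p\|^2 .
\]
The last step uses $|\partial_tQ|\leq C(R)\eta^2r^2\leq\tau^2\delta/2$, which holds for small $\eta$.

By duality this Carleman estimate yields a solution $h$, linear in $g$, with $\|e^{\tau\varphi}h\|\leq C\|e^{\tau\varphi}g\|$. Odd reflection and interior regularity show that $h$ is locally in $H^2$ up to the long sides and vanishes on them. On $N_m$ the coordinate $t$ exceeds its values on the support of $g$ by at least $d/2-5$. Hence
\[
 \|h\|_{L^2(N_m)}\leq Ce^{r(d+3)-4r(d/2-5)}\leq Ce^{-r}.
\]
On the whole region, $\|h\|\leq C\exp\big(r(d+3)+8C_0r\log R\big)$. Since $\theta_m=\sqrt\kappa\,r/(2K)$ and $R=\kappa^2$, this is at most $Ce^{\theta_m/2}$ for large $\kappa$.
\end{proof}

\section{Thin potentials}

The space $Y_m^0$ is defined by finitely many conditions, each belonging to a mode $j\in D_m$. For every crossing pair we set aside one of them: the condition $A_j=0$ of the wave $m_\nu$ with $j=\bj_{m'_\nu}$. Let $\mathcal A$ be the set of all remaining conditions of all waves. For $\alpha\in\mathcal A$ we denote the wave by $m(\alpha)$, the mode by $j(\alpha)$ and the functional by $\mathcal L_\alpha$.

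\begin{lemma}\label{lm:control}
For each $\alpha\in\mathcal A$, with $m=m(\alpha)$ and $j=j(\alpha)$, there is a smooth $L$-periodic potential $W_\alpha$ such that
\[
 \mathcal L_{\alpha'}\big(W_\alpha U_{m(\alpha')}\big)=\delta_{\alpha\alpha'}\qquad\text{for all }\alpha'\in\mathcal A .
\]
It is the periodic extension of $\phi(s)T$. Here $T$ is a sum of at most $C$ functions $E_\xi$ with $\xi\in S_m$, the function $\phi$ is supported in $|s|<1/r_m$, and
\[
 \|\phi^{(l)}\|_\infty\leq C_l\,\rho\,|j|\,r_m^{\,l+1}\qquad(l\geq0).
\]
\end{lemma}

\begin{proof}
Write $r=r_m$ and fix a nonnegative, nonzero $\chi_2\in C_0^\infty(-1,1)$. Let $\mu_0,\dots,\mu_N$, $N\leq3$, be real numbers of size at most $Cr$, with $\mu_i\neq\mu_0$ for $i\geq1$. A multiple $\phi$ of $\prod_{i\geq1}(-\partial_s-\mu_i)\chi_2(rs)$ satisfies
\begin{equation}\label{eq:moments}
 \int\phi\, e^{\mu_is}\dd s=\delta_{i0},\qquad \|\phi^{(l)}\|_\infty\leq C_lr^{l+1}\prod_{i\geq1}\frac r{|\mu_0-\mu_i|}.
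\end{equation}
It suffices to achieve $\mathcal L_\alpha(W_\alpha U_m)=\pm\frac14$ and then to rescale. By Lemma \ref{lm:cross}, we only have to consider the conditions of the wave $m$ and of its crossing partner, if it has one.

\medskip\noindent
{\em Case 1. $m=0$.} For integers $a,b,J\geq1$,
\[
 -2\sin bx\,\sum_{i=0}^{J-1}\cos\big((a+(2i+1)b)x\big)=\sin ax-\sin\big((a+2Jb)x\big).
\]
Apply this in both variables, with $a$ and $b$ the components of $j$ and $\bj_0$, and with $J=\lceil\Lambda/\eta\rceil$. We obtain $T$ such that $4Te_{\bj_0}-e_j$ has no modes in $D_0$. The functionals $A_j$ and $B_j$ correspond to the exponents $\pm\beta_j-\beta_{\bj_0}$, which differ by at least $2$. Thus \eqref{eq:moments} separates them, and the product in it is at most $C\rho$.

\medskip\noindent
{\em Case 2. $m\neq0$, and the wave has no partner.} Order the two transversal coordinates as $(a,b)$ so that $\bj:=\bj_m=(r,\eta r)$. Then $j_a<r/2$. We take $T=E_\xi$, where $\xi$ is one of
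\[
 \xi^\pm:=(r\pm j_a,\ j_b+\eta r)\in S_m .
\]
By \eqref{eq:prod}, $E_\xi e_{\bj}$ contains $e_j$ with coefficient $\pm\frac14$. The only other mode in it that can lie in $D_m$ is $(j_a,j_b+2\eta r)$. The corresponding exponents are
\[
 \mu_0=\beta(j)-\beta(\bj),\qquad \mu_1=\beta(j_a,j_b+2\eta r)-\beta(\bj),
\]
and $\mu_1-\mu_0\geq cr$. So \eqref{eq:moments} applies with a bounded product.

\medskip\noindent
{\em Case 3. The wave has a partner.} In the same coordinates the partner has the mode $\bj'=(\eta r',r')$, where $r'=K^{\pm2}r$. Write $j=\bj'+p$. If $|\eta r+p_b|\geq r'/2$, the conditions of the partner are not affected by $E_{\xi^\pm}$, and Case 2 applies.

Otherwise $|j|\geq cr$, and the partner is affected through at most two modes. Up to the sign of an index, these are $\bj+(o,p_b)$, where
\[
 o\in\{p_a,\ p_a+2\eta r'\}\ \text{ for }\xi^+,\qquad o\in\{-p_a,\ -p_a-2\eta r'\}\ \text{ for }\xi^-.
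\]
The partner uses the coordinate $-s$, so its exponents are $\beta(\bj')-\beta(\bj+(o,p_b))$. The difference between $\mu_0$ and such an exponent is
\[
 \mu(o)=\beta(\bj'+p)-\beta(\bj')+\beta\big(\bj+(o,p_b)\big)-\beta(\bj).
\]
For small $\eta$ we have $r+o\geq r/4$, and hence $\mu'(o)\geq c$. Consequently, for either choice of $\xi$, at least one of the two values satisfies $|\mu(o)|\geq cr$. Also, at most one integer $o$ in this range has $|\mu(o)|$ below a sufficiently small constant $c'>0$. We claim that for one choice of $\xi$ both values satisfy $|\mu(o)|\geq c'$, unless $p=0$.

If $p_a\neq0$, the two sets of offsets are disjoint, because $j_a=p_a+\eta r'\geq1$. The claim follows.

If $p_a=0$ and $p_b\neq0$, the two sets have only $o=0$ in common, and
\[
 \mu(0)=\int_0^{p_b}\left[\frac{r'+y}{\beta(\eta r',r'+y)}+\frac{\eta r+y}{\beta(r,\eta r+y)}\right]\dd y .
\]
On this interval $r'+y\geq r'/4$ and $|\eta r+y|\leq r'/2$. The first term is therefore at least $1-8\eta^2$. The second has modulus at most $1-c(K)$, with $c(K)>0$ depending only on $K$. For small $\eta$ we get $|\mu(0)|\geq c'$, and the claim follows again.

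We now apply \eqref{eq:moments} with $\mu_0$, $\mu_1$ and the two exponents of the partner. The product is at most $Cr\leq C|j|$.

Finally let $p=0$. Since $\alpha\in\mathcal A$, we have $m=m'_\nu$. Choose $\xi^+$. The offset $o=0$ corresponds to the condition that was set aside, so we omit its exponent. The other offset has $\mu(2\eta r')\geq cr$.
\end{proof}

For a family $\bc=(c_\alpha)_{\alpha\in\mathcal A}$ of real numbers, set
\[
 V(\bc):=\sum_\alpha c_\alpha W_\alpha,\qquad \|\bc\|:=\sup_m\ e^{\Phi_m}\sum_{m(\alpha)=m}|j(\alpha)|\,|c_\alpha| .
\]
The next lemma is the place where the thinness of the potentials is used.

\begin{lemma}\label{lm:product}
If $\|\bc\|<\infty$, then $V=V(\bc)$ is smooth and $\|V\|_\infty\leq C\rho^2\|\bc\|$. For all $m$,
\[
 \|VU_m\|_{Y_m}\leq C\rho\|\bc\|,\qquad \|Vv\|_{Z_m}\leq C\rho^2\|\bc\|\,\|v\|_{X_m}.
\]
\end{lemma}

\begin{proof}
The derivatives of order $l$ of the terms with $m(\alpha)=m$ sum to at most $C_l\rho\, r_m^{l+1}e^{-\Phi_m}\|\bc\|$. Since $\Phi_m$ grows exponentially in $|m|$, the first two assertions follow from \eqref{eq:sizes}.

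In $\Sigma_m$ write $V=\sum_\xi V_\xi(s)E_\xi$, and put $\langle V_\xi\rangle:=\int|V_\xi|e^{|\xi||s|}\dd s$. On the support of each $W_\alpha$ we have $|\xi||s|\leq C_1$. The terms that belong to a wave $m'\equiv m$ therefore contribute at most $C\rho e^{-\Phi_{m'}}\|\bc\|$ to $\sum\langle V_\xi\rangle$, and they have $|\xi|\leq C_1r_{m'}$. Let $\varpi_\xi:=\exp(\Phi_m\min(1,2|\xi|/r_m))$. We claim that
\begin{equation}\label{eq:Vsums}
 \sum_\xi(1+|\xi|)\langle V_\xi\rangle\leq C\rho^2\|\bc\|,\qquad \sum_\xi\varpi_\xi\langle V_\xi\rangle\leq C\rho\|\bc\| .
\end{equation}
The first bound is immediate. For the second we need
\[
 \sum_{m'\equiv m}\exp\big(\Phi_m\min(1,2C_1r_{m'}/r_m)-\Phi_{m'}\big)\leq C .
\]
Each value of $\iota$ is taken by at most two indices $m'\equiv m$. So the terms with $\iota(m')\geq\iota(m)$ have a bounded sum.

Suppose $\iota(m')<\iota(m)$ and let $p:=|m|-|m'|$. Then $p\geq M/2$. Indeed, either $p\geq M$, or $|m|+|m'|=\nu M$ for an integer $\nu$; in the second case $p<M/2$ would give $\iota(m)=\iota(m')=\nu$. It follows that $\Phi_m/\Phi_{m'}\leq2^{4p/M}$, whereas $r_{m'}/r_m\leq K^2\kappa^{1-p/2}$. For large $M$ the exponent is thus at most $-\Phi_{m'}/2$. This proves \eqref{eq:Vsums}.

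If $e_{j'}$ occurs in $E_\xi e_j$, then $|j'-j|\leq|\xi|$. Hence
\[
 w_j(s)\leq e^{|\xi||s|}w_{j'}(s),\qquad \omega_{j'}\leq\varpi_\xi\,\omega_j .
\]
Together with \eqref{eq:Vsums}, this bounds $VU_m$ and $Vv$ in $Y_m$. For the additional sum in the norm of $Z_m$, let $j'\in D_m$. If $|j|\geq r_m/2$, then $|j'|\leq C|j|$, so $\omega_{j'}|j'|\leq C\varpi_\xi\,\omega_j|j|$. If $|j|<r_m/2$, then $\omega_j=e^{\Phi_m}\geq\omega_{j'}$, so $\omega_{j'}|j'|\leq(1+|\xi|)\,\omega_j|j|$. Both cases are covered by \eqref{eq:Vsums}.
\end{proof}

\section{The trapped wave}

Let $f=(f_m)_{m\in\Z}$ with $f_m\in Y^0_m$ and $\|f\|:=\sup_m\|f_m\|_{Y_m}<\infty$. Apply Lemma \ref{lm:ext} to $U_m+Gf_m$. Let $\vartheta(s)$ be a smooth function that rises from $0$ to $1$ inside $(-1/\rho,1/\rho)$, with $|\vartheta^{(l)}|\leq C\rho^l$ for $l\leq2$. Define $u_m$ in $\Sigma_m$ by
\[
 u_m:=U_m+Gf_m+\vartheta(s)h^++\vartheta(-s)h^- .
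\]
Continue it by $v^\pm$ on the two sides, and cut it off to zero inside the gates $\Sigma_{m\pm1}$ by cutoffs of the same kind. Put
\[
 u:=\sum_ma_mu_m .
\]
This sum is locally finite, and $Pu=0$ outside the gates. In $\Sigma_m$ we have
\begin{equation}\label{eq:local}
 u=a_m\big(U_m+Gf_m+z_m\big),
\end{equation}
where $z_m$ collects the two terms containing $h^\pm$ and the contributions of the two neighbours. It is an affine function of $f$.

\begin{lemma}\label{lm:error}
For large $\rho$ and all $m$,
\[
 \|z_m\|_{X_m}+\|Pz_m\|_{Z_m}\leq e^{-\eta\rho/2}(1+\|f\|).
\]
The linear part of $z_m$ satisfies the same bound with $\|f\|$ in place of $1+\|f\|$.
\end{lemma}

\begin{proof}
Each of the four terms is a cutoff times a solution $h$ of $Ph=0$ in $N_m$, and
\[
 \|h\|_{L^2(N_m)}\leq Ce^{-\eta r_m}(1+\|f\|).
\]
For $h^\pm$ this is 1) of Lemma \ref{lm:ext}. For the predecessor, 3) gives the factor $e^{\theta_m}e^{-2\theta_m}\leq e^{-r_m}$. For a successor $m'$, 4) gives $e^{-\theta_{m'}}e^{\theta_{m'}/2}\leq e^{-r_m/(2K)}$.

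Each coefficient $h_j$ is a combination of $e^{\pm\beta_js}$. In the gate it therefore satisfies
\[
 |h_j|+|h_j'|\leq Ce^{-2|j|}\|h\|_{L^2(N_m)}.
\]
Since $w_j\geq e^{-|j|}$ and $\omega_j\leq e^{\Phi_m}$, the norms in question are at most $C\rho^2e^{\Phi_m-\eta r_m}(1+\|f\|)$. Finally, $\Phi_m\leq\eta r_m/4$ for all $m$ when $\rho$ is large.
\end{proof}

To each condition that was set aside we attach a source $g_\nu=\phi_\nu(s)e_{\bj_{m'_\nu}}$ in $\Sigma_{m_\nu}$. Here $\phi_\nu\geq0$ is smooth and supported in $|s|<1/r_{m_\nu}$, and it is normalized by $A_{\bj_{m'_\nu}}(g_\nu)=1$. We first solve the equation up to these sources.

\begin{lemma}\label{lm:fixed}
For large $\rho$ there are $\bc$ and $f$ with $\|\bc\|+\|f\|\leq\rho^{-4}$, and a bounded sequence $(\epsilon_\nu)$, such that $V=V(\bc)$ satisfies
\begin{equation}\label{eq:residual}
 (P+V)u=\sum_{\nu\geq1}\epsilon_\nu\,a_{m_\nu}\,g_\nu .
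\end{equation}
\end{lemma}

\begin{proof}
Given $(\bc,f)$, let $V=V(\bc)$ and
\[
 F_m:=VGf_m+(P+V)z_m .
\]
By \eqref{eq:local}, $(P+V)u=a_m(f_m+VU_m+F_m)$ in $\Sigma_m$. Define a new pair $(\tilde\bc,\tilde f)$ by
\[
 \tilde c_\alpha:=-\mathcal L_\alpha(F_{m(\alpha)}),\qquad \tilde f_m:=-V(\tilde\bc)U_m-F_m .
\]
If $m=m_\nu$, we add $\epsilon_\nu g_\nu$ to $\tilde f_m$, where $\epsilon_\nu:=A_{\bj_{m'_\nu}}\big(V(\tilde\bc)U_m+F_m\big)$. By Lemma \ref{lm:control}, $\tilde f_m\in Y_m^0$ for all $m$.

The map $(F_m)\mapsto(\tilde\bc,\tilde f)$ is linear. By \eqref{eq:G} we have $\|\tilde\bc\|\leq C\sup_m\|F_m\|_{Z_m}$, and
\[
 |\epsilon_\nu|+\|\epsilon_\nu g_\nu\|_{Y_m}\leq C\|V(\tilde\bc)U_m+F_m\|_{Y_m}\qquad(m=m_\nu).
\]
Lemma \ref{lm:product} then gives $\|\tilde\bc\|+\|\tilde f\|\leq C\rho\sup_m\|F_m\|_{Z_m}$.

The map $(\bc,f)\mapsto(F_m)$ is a polynomial of degree two. By \eqref{eq:G} and Lemmas \ref{lm:product} and \ref{lm:error}, its constant and linear parts have norms at most $C\rho^2e^{-\eta\rho/2}$, and its quadratic part has norm at most $C\rho^2$. For large $\rho$, the composed map is therefore a contraction of the closed ball of radius $\rho^{-4}$ into itself. Its fixed point satisfies \eqref{eq:residual}.
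\end{proof}

From now on $u$ is the function given by this lemma. By 4) of Lemma \ref{lm:ext},
\begin{equation}\label{eq:decay}
 \|a_mu_m\|_{L^2(\Omega)}\leq Ca_me^{\theta_m/2}\leq Ce^{-r_m/2}\qquad(m\neq0).
\end{equation}
The right hand side of \eqref{eq:residual} decays in the same way. By Caccioppoli's inequality so does $\nabla u$, and hence $u\in H_0^1(\Omega)$. The remaining sources are removed by a reciprocity argument.

\begin{lemma}\label{lm:zero}
For large $\rho$, $\epsilon_\nu=0$ for all $\nu$.
\end{lemma}

\begin{proof}
Let $u^{(\nu)}(x):=u(x_1-\nu L,x_2,x_3)$. The operator $P+V$ is symmetric and $L$-periodic. Therefore $((P+V)u,u^{(\nu)})=((P+V)u,u^{(-\nu)})$, and \eqref{eq:residual} gives
\begin{equation}\label{eq:recip}
 \sum_{i\geq1}\epsilon_i\,a_{m_i}\big(g_i,\ u^{(\nu)}-u^{(-\nu)}\big)=0\qquad(\nu\geq1).
\end{equation}
In the gate $m_i$, the function $u^{(\pm\nu)}$ is given by \eqref{eq:local} with $m=m_i\mp\nu M$. The source $g_i$ sees only the mode $j=\bj_{m_i'}$. On its support $w_j\leq e^{|j||s|}\leq C$, whichever gate the weight belongs to. Since $\int\phi_i\leq C$, we get
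\[
 \big|(g_i,u^{(\pm\nu)})\big|\leq Ca_{m_i\mp\nu M}.
\]
For $i=\nu$ and the upper sign, the index is $m_\nu-\nu M=m'_\nu$. In the coordinate $s$ of the gate $m_\nu$, this wave is $e^{\beta_js}e_j$. The normalization of $g_\nu$ and the smallness of $Gf_m+z_m$ give
\[
 (g_\nu,u^{(\nu)})=\tfrac{\pi^2}4\,a_{m'_\nu}\big(1+O(\rho^{-4})\big).
\]
By \eqref{eq:sizes}, $a_{m_\nu}a_{m'_\nu}\geq\exp(-2C_2\rho\,\kappa^{1+\nu M/4})$.

Every other term of \eqref{eq:recip} contains a factor $a_m$ with $|m|\geq(\nu+p)M/2-1$. Here $p=|i-\nu|\geq1$ for the terms with $u^{(\nu)}$, and $p=i$ for those with $u^{(-\nu)}$. By \eqref{eq:sizes} this factor is at most $\exp(-\rho\,\kappa^{(\nu+p)M/4-1})$, and all other amplitudes are at most $1$. Each value of $p$ occurs at most three times. If $M$ is so large that $\kappa^{M/4}\geq4C_2\kappa^2$, then
\[
 |\epsilon_\nu|\leq C\sum_{p\geq1}\exp\big(-\tfrac12\rho\,\kappa^{pM/4-1}\big)\,\sup_i|\epsilon_i|\leq\tfrac12\sup_i|\epsilon_i|
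\]
for all $\nu$, provided $\rho$ is large. The sequence is bounded, so it vanishes.
\end{proof}

\begin{theorem}\label{th:main}
Let $k=1/2$. There are $L>0$, a smooth $L$-periodic function $\zeta\geq\pi$, and a smooth function $n\geq1/2$ on $\overline\Omega$ that is $L$-periodic in $x_1$, such that \eqref{eq:helm} has a real solution $u\in H_0^1(\Omega)\setminus\{0\}$. There are constants $C,c>0$ with
\[
 \|u\|_{H^1(\Omega\cap\{|x_1|>y\})}\leq C\exp\big(-c\,e^{cy}\big)\qquad(y>0).
\]
\end{theorem}

\begin{proof}
By Lemmas \ref{lm:fixed} and \ref{lm:zero}, $(P+V)u=0$. By Lemma \ref{lm:product}, $V$ is smooth and $\|V\|_\infty\leq C\rho^{-2}\leq1/8$. Since $q\leq0$, the index $n=1-4q-4V$ is smooth, $L$-periodic and at least $1/2$. By \eqref{eq:local}, the coefficient of $e_{\bj_0}$ in $u$ at $x_1=0$ is $1+O(\rho^{-4})$, so $u\neq0$. The decay follows from \eqref{eq:decay}, \eqref{eq:sizes} and Caccioppoli's inequality.
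\end{proof}

\section{The Floquet-Bloch transform}

We return to the question from the introduction.

\begin{corollary}\label{cr:FB}
Let $\Omega$, $n$, $k$ and $u$ be as in Theorem \ref{th:main}.
\begin{itemize}
\item[1)] With the Dirichlet condition, $k^2$ is an eigenvalue of infinite multiplicity of $-n^{-1}\Delta$. Likewise, $0$ is an eigenvalue of infinite multiplicity of the periodic Schr\"odinger operator $-\Delta-k^2n$.
\item[2)] For every $\alpha\in\C$, problem \eqref{eq:helm} has a nontrivial solution $e^{\ii\alpha x_1}w(x)$ with $w$ $L$-periodic in $x_1$.
\item[3)] Let $F\in C_0^\infty(\Omega)$ with $\int Fu\neq0$. The solutions $u_\varepsilon\in H^1_0(\Omega)$ of $\Delta u_\varepsilon+(k^2+\ii\varepsilon)nu_\varepsilon=F$ are unbounded in $L^2_{loc}$ as $\varepsilon\to0^+$.
\item[4)] In the straight cylinder $\R\times\{1<|(x_2,x_3)|<2\}$, some operator $-\tilde n^{-1}\nabla\cdot A\nabla$ with smooth, real, positive definite, periodic coefficients has a Dirichlet eigenvalue.
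\end{itemize}
\end{corollary}

\begin{proof}
1) The translates $u^{(\nu)}$ are eigenfunctions of equal norm that converge weakly to zero.

2) By the decay of $u$, its Floquet-Bloch transform
\[
 w(\alpha,x)=\sum_{\nu\in\Z}u(x_1+\nu L,x_2,x_3)\,e^{-\ii\alpha(x_1+\nu L)}
\]
is an entire function of $\alpha$ with values in the periodic $H^1$ space. It does not vanish identically, and it solves the homogeneous cell problem for every $\alpha$. At a given $\alpha$, its first nonzero Taylor coefficient is the required solution.

3) By the spectral theorem, $\ii\varepsilon u_\varepsilon$ converges in $L^2$ to the projection of $F/n$ onto the eigenspace. This projection is nonzero because $\int Fu\neq0$.

4) The index $n$ is even and $2\pi$-periodic in $x_3$. Odd reflection therefore extends $u$ to a solution that is $2\pi$-periodic in $x_3$. Now use $1+x_2/\zeta(x_1)$ as the radius and $x_3$ as the angle.
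\end{proof}

By 2), no contour avoids the singular parameters. By 1), no radiation condition that admits rapidly decaying solutions gives uniqueness. By 4), the phenomenon is not caused by the edges of $\Omega$.

\section{Further comments}

For three-dimensional closed waveguides, the discreteness of the singular parameters is thus a real hypothesis. It has to be assumed, or verified for the structure at hand, before contour deformations of the kind used in \cite{Z22,KZ} are applied. The example is consistent with \cite{Fr}: the domain has planes of symmetry orthogonal to its axis, but the refractive index does not share them.

Several questions remain open. Our index is smooth but not analytic, and it is not constant. Whether a periodic surface alone, with $n\equiv1$, can trap a wave is not decided here. We have treated only sound-soft walls. The construction also does not apply to operators that are periodic in all three directions of $\R^3$, where a flat band imposes conditions for all transversal Floquet parameters at once. Finally, the period and the frequencies are very large, and we have not tried to reduce them to a range that could be tested numerically.

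\begin{thebibliography}{99}
\bibitem{Fi} N. Filonov, Second-order elliptic equation of divergence form having a compactly supported solution, {\em J. Math. Sci.} 106 (2001), 3078--3086.
\bibitem{FJ} S. Fliss and P. Joly, Solutions of the time-harmonic wave equation in periodic waveguides: asymptotic behaviour and radiation condition, {\em Arch. Ration. Mech. Anal.} 219 (2016), 349--386.
\bibitem{Fr} L. Friedlander, Absolute continuity of the spectra of periodic waveguides, {\em Contemp. Math.} 339 (2003), 37--42.
\bibitem{Ho} V. Hoang, The limiting absorption principle for a periodic semi-infinite waveguide, {\em SIAM J. Appl. Math.} 71 (2011), 791--810.
\bibitem{KF} I. Kachkovskiy and N. Filonov, Absolute continuity of the spectrum of a periodic Schr\"odinger operator in a multidimensional cylinder, {\em St. Petersburg Math. J.} 21 (2010), 95--109.
\bibitem{KL} A. Kirsch and A. Lechleiter, A radiation condition arising from the limiting absorption principle for a closed full- or half-waveguide problem, {\em Math. Methods Appl. Sci.} 41 (2018), 3955--3975.
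\bibitem{KZ} A. Kirsch and R. Zhang, The PML-method for a scattering problem for a local perturbation of an open periodic waveguide, arXiv:2401.00730.
\bibitem{KOS} T. Kobayashi, K. Ono and T. Sunada, Periodic Schr\"odinger operators on a manifold, {\em Forum Math.} 1 (1989), 69--79.
\bibitem{KLP} S. Krymskii, A. Logunov and F. Pagano, preprint on elliptic eigenfunctions with double exponential decay in a cylinder, 2025.
\bibitem{Ku93} P. Kuchment, {\em Floquet Theory for Partial Differential Equations}, Birkh\"auser, Basel, 1993.
\bibitem{Ku16} P. Kuchment, An overview of periodic elliptic operators, {\em Bull. Amer. Math. Soc.} 53 (2016), 343--414.
\bibitem{Me} V. Z. Meshkov, On the possible rate of decay at infinity of solutions of second order partial differential equations, {\em Math. USSR-Sb.} 72 (1992), 343--361.
\bibitem{Pl} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, {\em Bull. Acad. Polon. Sci.} 11 (1963), 95--100.
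\bibitem{SW} A. V. Sobolev and J. Walthoe, Absolute continuity in periodic waveguides, {\em Proc. London Math. Soc.} 85 (2002), 717--741.
\bibitem{SS} T. A. Suslina and R. G. Shterenberg, Absolute continuity of the spectrum of the magnetic Schr\"odinger operator with a metric in a two-dimensional periodic waveguide, {\em St. Petersburg Math. J.} 14 (2003), 305--343.
\bibitem{Th} L. E. Thomas, Time dependent approach to scattering from impurities in a crystal, {\em Comm. Math. Phys.} 33 (1973), 335--343.
\bibitem{Z22} R. Zhang, Exponential convergence of perfectly matched layers for scattering problems with periodic surfaces, {\em SIAM J. Numer. Anal.} 60 (2022), 804--823; arXiv:2107.02032.
\end{thebibliography}

\end{document}
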